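# Short geodesics in triangulations of hyperbolic 3–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a hyperbolic 3–manifold of finite volume with an arbitrary triangulation. We show that the link formed by the sufficiently short closed geodesics of $N$ can be isotoped to meet each tetrahedron in a bounded number of straight segments. Neither the bound nor the meaning of "short" depends on $N$ or on the triangulation. Hence every triangulation of a long Dehn filling contains the filling cores after a bounded subdivision.

As an application, layering and folding realises the complexity of all long Dehn fillings up to a universal factor. We also show that adding its short geodesics to a hyperbolic link multiplies the crossing number by at most a universal constant.

## 1 Introduction

The **complexity** $c(N)$ of a compact 3–manifold $N$ is the smallest number of tetrahedra in a semi-simplicial triangulation of $N$. An upper bound needs one good triangulation, whereas a lower bound has to hold for all of them.

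Dehn filling shows this difficulty clearly. One triangulates a filling $M(\alpha)$ by triangulating $M$, layering tetrahedra on its boundary, and folding the boundary up. But an arbitrary triangulation of $M(\alpha)$ need not arise in this way, and the filling cores could in principle be very complicated curves in it. Jaco, Rubinstein, Spreer and Tillmann [9] avoid the problem for even fillings by using a $\mathbb Z_2$–cohomology class, which can be seen in every triangulation. Hobkirk and Spreer [6] recently used $\mathbb Z_3$–classes in a similar way for lens spaces. Such classes are not available for a general filling.

A more direct approach is to find the cores. Lackenby [14] proved that every triangulated solid torus has a core meeting each tetrahedron in one of finitely many tangles. Lackenby and Schleimer [15] extended this to cores of lens spaces, and Jackson [7] to singular fibres of bounded Seifert fibred spaces, each with a few exceptions. These proofs start from a disc, torus or annulus that can be made normal or almost normal. The boundary of a Margulis tube is compressible and is not a Heegaard surface, so they do not apply to hyperbolic manifolds. There, short geodesics are known to be unlinked with respect to fibres and strongly irreducible Heegaard surfaces, by work of Otal, Souto and Breslin (see [2]), with "short" depending on the genus.

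We prove the hyperbolic case. Call a geodesic link **well collared** if its 13–neighbourhood is a disjoint union of embedded solid tori. There is a universal $\ell_0>0$ such that the closed geodesics shorter than $\ell_0$ always form a well collared link [16].

**Theorem 10.** *There is a constant $C$ with the following property. Let $N$ be a compact orientable 3–manifold whose interior is hyperbolic of finite volume, let $\Gamma\subset N$ be a well collared geodesic link, and let $\mathcal T$ be any triangulation of $N$. Then $\Gamma$ is isotopic to a link that misses the edges of $\mathcal T$ and meets each tetrahedron in at most $C$ straight segments.*

The theorem controls the isotopy class of $\Gamma$, so it allows $\Gamma$ to be drilled out. It makes no assumption on homology, volume, genus or the number of components, and $N$ need not be Haken.

Write $c(M,\alpha)$ for the smallest size of a triangulation of $M(\alpha)$ obtained by layering and folding from a triangulation of $M$ with two-triangle boundary tori.

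**Corollary 11.** *There is a constant $C'$ such that, for every orientable cusped hyperbolic 3–manifold $M$ of finite volume and every filling $\alpha$ of all its cusps that avoids finitely many slopes on each cusp,*
$$c(M(\alpha))\ \le\ c(M,\alpha)\ \le\ C'\,c(M(\alpha)).$$

Thus any lower bound for triangulations of $M$ with prescribed boundary gives a lower bound for the closed manifold, for odd and even slopes alike. The cusped case of Theorem 10 also applies to link diagrams.

**Corollary 12.** *There is a constant $C''$ such that, if $K\subset S^3$ is a hyperbolic link and $\Gamma$ is a well collared geodesic link in its complement, then $\operatorname{cr}(K\cup\Gamma)\le C''\operatorname{cr}(K)$.*

We have not computed the constants. In particular, we do not determine the complexity of general Dehn fillings up to an additive constant, as [9] does for certain even families.

The proof has three stages.

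- Section 3 encloses $\Gamma$ in solid tori cut out by least area planes. This construction, and the identification of the cores by deforming the notion of area, adapt Gabai's insulator method [5]. We use closed quasi-Fuchsian surfaces and the PL area of Jaco and Rubinstein [8] in place of his laminations.
- Section 4 contains the main new argument. The solid tori may cross a face of $\mathcal T$ arbitrarily often, but we show that their first homology is carried by at most seven crossings per face.
- Section 5 turns the resulting curves into cores, using Lackenby's parallelity bundles [13, 14] as in [15].

## 2 Background

### 2.1 Bounded links

A link is **bounded** in $\mathcal T$ if it misses the edges, is transverse to the faces, and meets each tetrahedron in a universally bounded number of straight segments. A **bounded subdivision** is a linear subdivision with a universally bounded number of tetrahedra in each original one.

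A link that is bounded in a bounded subdivision is bounded in $\mathcal T$. Conversely, after a small isotopy a bounded link lies in the 1–skeleton of a bounded subdivision. To see this, make its points on the faces into vertices, triangulate a slightly smaller copy of each tetrahedron so as to contain its segments, and fill in the collars.

### 2.2 Normal surfaces and core curves

A **returning arc** of a surface is an arc in a face with both ends on the same edge. We use normalisation in the following standard form.

**(N)** A closed incompressible surface $F$ in an irreducible manifold, transverse to a triangulation, is isotopic to a normal surface $F_0$ meeting each edge at most as often as $F$ does. If $F$ has a returning arc, one of these numbers drops. If none drops, $F_0$ meets the faces in the same arcs as $F$, and only circles are deleted.

Cutting along a normal surface cuts the handle structure dual to the triangulation into handles. Those lying between two parallel pieces of the surface are **parallelity handles**. Their union is an $I$–bundle, the **parallelity bundle**, whose horizontal boundary lies in the surface [13].

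In an **affine** handle structure, the 0– and 1–handles are identified with polyhedra, glued affinely along faces; see [14, §4].

**Theorem 1** (Lackenby [14, Theorem 4.2]). *Take an affine handle structure on a solid torus in which each 0–handle meets the 1–handles in at most four discs, and each 1–handle meets the 2–handles in at most three discs. Then some core lies in the union of the 0– and 1–handles, and crosses each 1–handle in at most 24 product arcs. Its arcs in each 0–handle are simultaneously parallel to arcs in the boundary of that polyhedron, each meeting each face in at most six straight segments.*

### 2.3 Quasi-Fuchsian surfaces

Let $\mathbb H^3/G$ be orientable and of finite volume.

**Theorem 2** (Kahn–Markovic [10], Kahn–Wright [11]). *Given $K>1$ and two planes in $\mathbb H^3$ at positive distance, $G$ has a closed $K$–quasi-Fuchsian surface subgroup whose limit circle lies between the ideal circles of the two planes.*

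Let $H$ be such a subgroup, with $K$ close to 1. It preserves a minimal disc [4], whose principal curvatures are at most $1/2$ in absolute value [18, Theorem A]. The normal exponential map of this disc is then a diffeomorphism onto $\mathbb H^3$, and the 1–neighbourhood of the disc is convex [3]. We call this neighbourhood the **slab**. It is fibred by geodesic segments of length 2.

The subgroup $H$ is separable in $G$ [1, 20]. Hence the quotient of the slab by $H$ embeds in a finite cover of $\mathbb H^3/G$ [17].

## 3 Solid tori cut out by least area planes

Let $N,\Gamma,\mathcal T$ be as in Theorem 10, and regard $N$ as a large compact core of $\mathbb H^3/G$. After two barycentric subdivisions, $\mathcal T$ is simplicial. After an isotopy of $\mathcal T$, some subdivision $\mathcal T'$, of uncontrolled size, contains $\Gamma$ in its 1–skeleton.

The lifts $\ell_p$ of the components of $\Gamma$ are the **axes**. Distinct axes are at distance at least 26. Let $\gamma_p$ generate the stabiliser of $\ell_p$, and put $V_p=\mathbb H^3/\langle\gamma_p\rangle$. Let $\theta_p$ be the angular coordinate about $\ell_p$. It takes values in a circle, which $\gamma_p$ rotates.

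### 3.1 The surfaces

Put $\varepsilon=10^{-4}$. On a half-space at distance 11 from $\ell_p$, the angle $\theta_p$ varies by $2\arcsin(1/\cosh 11)<\varepsilon$.

Given a half-space at distance 13 from $\ell_p$, apply Theorem 2 to the planes at distances 11 and 12 along the same perpendicular. This gives an open disc $D\subset S^2_\infty$, bounded by a limit circle, that contains the closed ideal disc of the half-space. Modulo $\gamma_p$ these half-spaces form a compact family, so finitely many $\gamma_p$–orbits of discs suffice for all of them. Choosing these orbits $G$–equivariantly, we obtain families $\mathcal D_p$ with the following properties.

**(D1)** The discs of $\mathcal D_p$ cover $S^2_\infty\setminus\partial\ell_p$. If $p\ne q$, there are $D\in\mathcal D_p$ and $D'\in\mathcal D_q$ with $D\cup D'=S^2_\infty$.

**(D2)** For $D\in\mathcal D_p$, the closure $\overline D$ misses $\partial \ell_p$, and $\theta_p$ stays within $\varepsilon/2$ of an angle $z_D$ on $\overline D$. The $z_D$ are chosen equivariantly.

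For the second part of (D1), use the two half-spaces bounded by the plane that bisects the common perpendicular of $\ell_p$ and $\ell_q$.

By separability, there is a finite regular cover $N'\to N$ such that, for each $D$, the stabiliser of $\partial D$ in $\pi_1N'$ lies in the chosen surface group, preserves $D$, and has a slab quotient that embeds in $N'$. This gives embedded incompressible surfaces $S_D\subset N'$. They fall into finitely many isotopy classes, which $G$ permutes.

**Lemma 3.** *Each $S_D$ is isotopic to a surface whose lifts meet an axis once if their limit circle separates its endpoints, and otherwise miss it.*

*Proof.* An axis meets the convex slab in a connected set. A fibre of the slab meets at most one axis, and meets it at most once unless it lies in that axis. So we can move the preimage of $\Gamma$ along the fibres of the embedded slab in $N'$ without creating self-intersections. Arcs joining opposite sides of the slab can be made to cross $S_D$ once, and all other components can be made to miss it. An axis that leaves the slab on opposite sides has its endpoints separated by the limit circle. ∎

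### 3.2 Area

We give positive integer weights $w_0$ and $w_1$ to the edges of $\mathcal T'$, for a large integer $\Lambda$.

- For $w_0$, edges in $\Gamma$ have weight $\Lambda$ and all others have weight 1.
- For $w_1$, edges in the 1–skeleton of $\mathcal T$ have weight $\Lambda^2$, the other edges in its 2–skeleton have weight $\Lambda$, and the rest have weight 1.

Put $w_t=(1-t)w_0+tw_1$ and lift these weights to $N'$. The weight $w_t(F)$ of a surface is the weighted number of its points on edges. We take $\Lambda$ so large that, in our finitely many isotopy classes, minimising $w_0$ or $w_1$ minimises the corresponding intersection numbers lexicographically.

Following [8], view each face of $\mathcal T'$ as an ideal triangle in the Klein model. Let $\operatorname{len}(F)$ be the total length of the intersection of $F$ with the faces. For a normal surface in one of our classes, with geodesic arcs, this is a proper, strictly convex function of the positions of its vertices on the edges. So there is a unique shortest position. It is **balanced**: at each vertex, the cosines of the angles between the edge and the arcs sum to zero.

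The shortest position is embedded. Uncrossing arcs shortens them, so the vertices appear in the right order. If two adjacent vertices coincided, balance would force all their arcs to coincide. Continuing in this way, the surface would double cover a one-sided surface, which our choice of $N'$ excludes.

Let $\mathcal N$ be the finite set of normal surfaces in our classes that, for some $t\in[0,1]$, have $w_t$ within 1 of the least weight in their class. Put them in shortest position, and choose $\delta>0$ with $\delta\operatorname{len}\le1/2$ on $\mathcal N$. Define the **area**
$$a_t(F)=w_t(F)+\delta\operatorname{len}(F).$$
A surface of $\mathcal N$ is **$t$–minimal** if it has least area among the members of $\mathcal N$ in its isotopy class. All weights are at least 1, so (N) gives the following.

**(A)** No isotopic surface has smaller area than a $t$–minimal one. A surface whose area exceeds the minimum by less than $1/2$ has the same arcs in the faces as a member of $\mathcal N$, up to normal isotopy.

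For $t=0,1$, the $t$–minimal surfaces have least weight, because the weights are integers.

We still have to choose the normal discs. Let $c_i$ be the distinct curves that the surfaces of $\mathcal N$ project to on the boundary of a tetrahedron $\Delta$ of $\mathcal T'$. Let $E_i\subset\partial\Delta$ be the disc bounded by $c_i$ that misses a fixed generic base point. In a collar $\partial\Delta\times[0,1]$, span $c_i$ by
$$(c_i\times[0,s_i])\cup(E_i\times\{s_i\}),$$
where the $s_i$ are distinct and increase with the Euclidean area of $E_i$. Disjoint curves then get disjoint discs, and every component of the intersection of two discs meets $\partial\Delta$. The resulting surfaces are polyhedral, and $G$ permutes the $t$–minimal ones.

The next lemma is a version of the exchange argument of [4, 8].

**Lemma 4.** *Let $A,B\subset\mathbb H^3$ be lifts of $t$–minimal surfaces, and let $O$ be a closed side of $B$. Then $A\cap O$ has no compact component.*

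*Proof.* We may assume that $A$ and $B$ cover distinct surfaces $S$ and $S'$. A compact component meets $B$, and therefore meets the 2–skeleton, by our choice of discs.

Push $S'$ off itself, away from $O$, moving each vertex a distance $s$ and keeping the arcs geodesic. For small $s$, the compact component is surrounded in $A$ by a null-homotopic curve of intersection that meets the 2–skeleton. Remove all curves of intersection lying inside tetrahedra by an isotopy there.

Among the discs in either surface that are bounded by curves of intersection, choose one, $E$, of least area. It is innermost. Call the surface containing it $F'$ and the other surface $F$. Then $\partial E$ bounds a disc $E'\subset F$. The surface $F^*=(F\setminus E')\cup E$ is embedded, is isotopic to $F$, and has no greater area.

Let $s\to0$ along a sequence for which the combinatorics are constant. The area of $F^*$ tends to the minimum. By (A), $F^*$ has no returning arcs, and its intersection with the faces converges to a shortest position. In particular, the limit has no corners and is balanced.

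Take a point of $\partial E$ in a face, where an arc $a$ of $F$ crosses an arc $a'$ of $F'$. The limits of $a$ and $a'$ are distinct, since the push separates equal arcs. They do not cross in the interior of the face, since the limit of $F^*$ would then have a corner. So they share an endpoint, which is the limit of vertices $v\in F$ and $v'\in F'$. There are three cases.

1. If $F^*$ contains both $v$ and $v'$, it has a returning arc.
2. If it contains neither, its limit has a corner at that endpoint.
3. Suppose it contains exactly one, say $v$. In the limit, the arcs of $F^*$ at $v$ are those of $F$, except that one or more have been replaced by arcs of $F'$ that crossed them. All the replacements tilt towards the same end of the edge. Since the limit of $F$ is balanced at $v$, the limit of $F^*$ is not. The case of $v'$ is symmetric.

Each case is a contradiction. ∎

### 3.3 The cells

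Fix $t$. A **$p$–plane** is a lift $A$ of a $t$–minimal surface whose limit circle is $\partial D$ for some $D\in\mathcal D_p$. Let $O_A$ be its closed side facing $D$, and put $z_A=z_D$. The set $O_A$ lies within bounded distance of the convex hull of $\overline D$, and for fixed $p$ these sets form a locally finite family. Define the **cell**
$$U_p=U_p(t)=\mathbb H^3\setminus\bigcup_{A\text{ a }p\text{–plane}}O_A .$$
By (D1), $U_p/\gamma_p$ is relatively compact in $V_p$. The cell misses the horoballs removed from $N$, since each of these lies in some $O_A$.

**Lemma 5.**

*(a) Closed sides of two lifts of $t$–minimal surfaces are disjoint if their closed ideal discs are.*

*(b) If $q\neq p$, then $U_q$ lies in the interior of $O_A$ for some $p$–plane $A$. Hence the cells are disjoint, and $U_p/\gamma_p$ embeds in $N$.*

*(c) There is an equivariant map $\varphi_p\colon\mathbb H^3\setminus U_p\to S^1$ that is within $\varepsilon$ of $z_A$ on each $O_A$, and within $2\varepsilon$ of $\theta_p$ far from $\ell_p$.*

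*Proof.* In (a), each plane meets the given side of the other in a compact set, which is empty by Lemma 4. Part (b) follows by applying (a) to the complements of the two discs in (D1).

For (c), choose equivariant functions $h_A\geq 0$, positive on $O_A$, whose supports meet only when the corresponding closed discs meet. In that case the angles $z_A$ differ by at most $\varepsilon$. Let $\varphi_p$ be the argument of $\sum h_Ae^{iz_A}$. ∎

We record three consequences.

- Each $p$–plane meets only finitely many others.
- If two $p$–planes meet, the values of $\varphi_p$ at any two points of their union differ by at most $3\varepsilon$.
- Extend $\varphi_p$ to a generic equivariant map $\mathbb H^3\to\mathbb C$. Its zero set projects to a link in $U_p/\gamma_p$. This link **generates $H_1(V_p)$**, because $\varphi_p$ is homotopic to $\theta_p$ outside a compact subset of $V_p$.

**Proposition 6.** *Exactly one component of $U_p/\gamma_p$ is not simply connected, and it is an open solid torus. For every $t$, the cores of these solid tori form a link in $N$ isotopic to $\Gamma$.*

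*Proof.* Choose $m$ so that every $O_A$ embeds in $Y=\mathbb H^3/\langle\gamma_p^m\rangle$, and remove their finitely many images one at a time.

At each step the plane $A$ meets what remains in simply connected pieces. Indeed, a loop in such a piece bounds a disc in $A$, and by Lemma 4 this disc misses every side removed earlier. So each step cuts along open discs and discards components. By van Kampen's theorem, at most one component remains non-simply-connected, and its fundamental group is $\pi_1Y$.

It follows that the components of $U_p/\gamma_p$ are $\pi_1$–injective in $V_p$, and at most one is not simply connected. There is one, since $U_p/\gamma_p$ carries $H_1(V_p)$. It is irreducible, because the sets $O_A$ are connected and unbounded. It is the interior of a compact manifold, because everything is polyhedral. So it is an open solid torus.

Suppose that every $t$–minimal surface is also $t'$–minimal. In $Y$, the solid torus for $t'$ is then obtained from the one for $t$ by cutting along discs and discarding components. No such disc is a meridian disc, so the two solid tori have a common core. Downstairs, the region between compact concentric copies of the two solid tori has two boundary components and is finitely covered by $T^2\times I$. It is therefore a product. So the core links for $t$ and $t'$ are isotopic.

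The areas $a_t$ are finitely many affine functions of $t$. Hence $[0,1]$ splits into finitely many intervals, on whose interiors the set of minimal surfaces is constant and is contained in the sets at the endpoints. So the isotopy class of the core link does not depend on $t$.

Finally, let $t=0$. Minimal surfaces meet the preimage of $\Gamma$ as few times as possible. By Lemma 3, no $p$–plane meets $\ell_p$, so $\ell_p\subset U_p$. The boundary of a compact solid torus in $U_p/\gamma_p$ containing $\ell_p/\gamma_p$ in its interior is incompressible in $V_p\setminus(\ell_p/\gamma_p)\cong T^2\times\mathbb R$. It is thus a level torus, and $\ell_p/\gamma_p$ is a core. ∎

## 4 Essential curves of bounded complexity

From now on $t=1$, and all simplices belong to $\mathcal T$ or its lifts. A 1–minimal surface meets the edges of $\mathcal T$ as few times as possible. By (N), it meets the faces in the arcs of a normal surface, together with some circles. Deleting a circle would reduce the second intersection number in the lexicographic order, so there are none. Thus each plane meets each face in normal arcs, and the boundary of each tetrahedron in normal curves of length three or four.

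### 4.1 Segments and pieces

A **segment** is a component of the intersection of a cell with an edge. A **piece** is a component of the intersection of a cell with a face. The interior of a piece is an open disc.

Two segments of $U_p$ on the same edge are separated by a $p$–plane. So a piece meets each edge in at most one segment. The same holds for a component of $U_p\cap\partial\Delta$, where $\Delta$ is a tetrahedron.

Put $\eta=1/100$.

**(F)** Let $\Sigma$ be a piece of $U_p$, or a component of $U_p\cap\partial\Delta$. The values of $\varphi_p$ on the frontier of $\Sigma$ lie in a union of arcs of total length less than $\eta$.

To prove (F), sort the normal arcs or curves of $p$–planes that touch the frontier by their normal type and by the side on which $\Sigma$ lies. There are at most 14 classes. Two members of one class must meet, since otherwise one of them separates $\Sigma$ from the other. So each class contributes an arc of length at most $3\varepsilon$.

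A segment of $U_p$ containing no vertex has both ends on $p$–planes. Its **width** is the distance, in $[0,\pi]$, between the values of $\varphi_p$ at its ends.

A piece containing no vertex is a **cap** if it meets exactly one edge, and a **band** if it meets exactly two. The **apex** of a band is the common vertex of those two edges. By (F), the segment of a cap has width at most $\eta$. Across a band, the values of $\varphi_p$ at corresponding ends differ by at most $\eta$.

A band is **wide** if both its segments have width at least 1. It is **screened** if the same face contains a wide band, of any cell, that has the same apex and lies farther from it. We call that wide band a **screen**.

A piece is **special** if it contains a vertex, meets all three edges, or is a wide band that is not screened. A face contains at most $3+1+3=7$ special pieces, counting all cells together.

### 4.2 Tracks

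A **track** is a sequence of segments $\sigma_0,\dots,\sigma_m$ of one cell, on edges $e_0,\dots,e_m$, together with bands $\beta_i$ joining $\sigma_{i-1}$ to $\sigma_i$. It is **screened** if all its bands are.

Glue copies of the faces containing the $\beta_i$ along the $e_i$ to form an abstract strip. Draw it with $e_0$ on the left and $e_m$ on the right. The track runs from left to right, and each apex lies on the top or the bottom boundary. Each $\sigma_i$ has a top end and a bottom end.

**Lemma 7.** *For a screened track in $U_p$, there is a $p$–plane that meets every $p$–plane through a bottom end. The same holds for the top ends. Hence $\varphi_p$ varies by at most $\eta$ over the bottom ends and over the top ends, and the widths vary by at most $2\eta$.*

*Proof.* We use induction on $m$, for all cells at once; the case $m=0$ is trivial. By symmetry it suffices to treat the bottom ends.

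The $p$–planes meet the strip in curves, which we call $p$–curves. They miss the track, and each crosses each $e_i$ at most once.

**Claim 1.** It suffices to find a $p$–curve running from $e_0$ to $e_m$ below the track.

*Proof of the claim.* Choose such a curve $c$ that meets $e_0$ as high as possible. Suppose that a $p$–curve through a bottom end misses $c$. It is then trapped between $c$ and the track. So it also runs from $e_0$ to $e_m$, and lies above $c$. This contradicts the choice of $c$, and so the plane of $c$ is the one required.

If every apex lies at the bottom, the bottom boundary is a single vertex. The $p$–curve through the bottom end of $\sigma_0$ then runs from $e_0$ to $e_m$, and we are done. Otherwise some screen lies below the track.

Call a track in the strip, in any cell, a **lane** if it is maximal subject to these conditions:

- it lies below the given track and crosses consecutive edges $e_i$;
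- all its segments have width at least $1/2$;
- it contains a wide band.

Lanes are disjoint, and each screen below the given track lies in one.

Say that one lane is above another if it is so on some $e_i$ that both meet. Two lanes keep their order wherever both are present. This relation has no cycles. Indeed, in a shortest cycle take the lane whose right end is farthest to the left. Both its neighbours in the cycle meet its last edge, so it could be omitted. We may therefore choose a lane $\tau$ with no lane above it. Write $\tau_i$ for its segment on $e_i$.

**Claim 2.** The lane $\tau$ runs from $e_0$ to $e_m$.

*Proof of the claim.* Consider a face of the strip that has a segment of $\tau$ on its left or right edge. Let $\omega$ be a screen of the band $\beta_i$ in that face.

If the apex is at the bottom, the segment of $\tau$ lies between the apex and $\beta_i$, hence between the apex and $\omega$. If the apex is at the top, then $\omega$ belongs to a lane, and that lane is not above $\tau$. So the segment either belongs to $\omega$, or again lies between the apex and $\omega$.

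In the latter situation, the piece containing the segment is confined to the corner cut off by $\omega$. It does not contain the apex, since its segment does not. It is not a cap, since its segment has width at least $1/2$. So it is a band screened by $\omega$. We conclude that every band of $\tau$ is wide or screened, and that wherever $\tau$ stops short of an end of the strip, a further band continues it.

Suppose that $\tau$ stops on $e_j$ with $j<m$. Let $\tau_k$ be its last segment of width at least 1. The bands between $\tau_k$ and $\tau_j$ are not wide, so they are screened, and there are fewer than $m$ of them. By induction, $\tau_j$ has width at least $1-2\eta$. The next segment then has width at least $1-4\eta>1/2$, which contradicts the maximality of $\tau$. The left end is treated in the same way. This proves the claim.

Let $\tau$ lie in $U_q$. If $q=p$, take the $p$–curve through the bottom end of $\sigma_0$. If $q\ne p$, Lemma 5(b) gives a $p$–plane that separates $U_p$ from $U_q$ and misses both; take a curve of this plane that crosses $e_0$ between $\sigma_0$ and $\tau_0$. In either case the curve is trapped between the two tracks. So it runs from $e_0$ to $e_m$, and Claim 1 applies. ∎

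### 4.3 The curves

**Proposition 8.** *After an isotopy, the solid tori of Proposition 6 contain a bounded link $L$ with one component in each of them. Every component of $L$ is homotopically essential in $N$.*

*Proof.* We shall extend $\varphi_p$ equivariantly over the 1–skeleton, as a map to $S^1$. Each oriented piece $P$ of $U_p$ then has an **index** $\iota(P)$, the winding number of $\varphi_p$ around its boundary.

**Claim.** The extension can be chosen so that $\iota$ vanishes on all pieces that are not special.

*Proof of the claim.* Extend arbitrarily over vertices and the segments containing them. These lie only in special pieces. Form a graph whose vertices are the other segments of $U_p$ and whose edges are the non-special bands. We treat its components separately.

Suppose first that a component contains a segment of width less than 1. On a track leading from that segment, every band after the one leaving the last such segment is wide, and hence screened. By Lemma 7, all widths in the component are at most $1+4\eta<2$. Extend $\varphi_p$ over each segment along the shorter arc of $S^1$. By (F), the total change of angle around a band or cap is then less than $2\pi$ in absolute value, so it is zero. The segment of every cap lies in a component of this kind.

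Suppose next that all widths in the component are at least 1. Then all its bands are screened. Fix one segment $\sigma$ in it. By Lemma 7, the two ends of every other segment have angles within $\eta$ of those of the two ends of $\sigma$. Extend over $\sigma$ in any way. Extend over each other segment, correspondingly oriented, so that its change of angle is within $2\eta$ of that along $\sigma$. Every band of the component then has index zero.

This last choice can be made equivariantly. By Lemma 7 the ends of the segments in such a component lie on only finitely many $p$–planes, so no non-trivial power of $\gamma_p$ preserves the component.

The remaining non-special pieces meet no edge, and have index zero by (F). This proves the claim.

Now form a graph $\mathcal G_p$. It has a vertex for each pair $(\Delta,\Sigma)$, where $\Sigma$ is a component of $U_p\cap\partial\Delta$. It has an edge for each piece, joining the vertices on the two sides of the face.

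The sum of the indices of the pieces of $\Sigma$ is the winding number of $\varphi_p$ along the frontier of $\Sigma$, which is zero by (F). Hence $\iota$ is a 1–cycle in the finite graph $\mathcal G_p/\gamma_p$.

The image of this cycle in $V_p$ crosses each face with the same algebraic multiplicity as the zero set of a generic extension of $\varphi_p$ to $\mathbb C$. It therefore generates $H_1(V_p)$. So the support of $\iota$ contains a simple cycle that is essential in $V_p$, and all edges of this cycle are special pieces. Choose one such cycle for each component of $\Gamma$.

It remains to realise the cycles as curves in $N$. Choose a point on each segment, in the interior of its edge. In each piece, choose a base point and disjoint arcs joining it to the points on its segments.

At each vertex $(\Delta,\Sigma)$ of a cycle, join the base points of the two special pieces by a simple path made of these arcs in $\Sigma$. This path crosses each edge of $\Delta$ at most once. There are at most 14 such paths on $\partial\Delta$, because its faces contain at most 28 special pieces. The paths are disjoint, because they lie in different components $\Sigma$.

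So each face contains a bounded number of the arcs used. After an isotopy preserving every simplex, they are polygonal with a bounded number of segments. Push the interior of each path slightly into its tetrahedron. The result is a bounded link inside the images of the cells. Its components are essential, so they lie in the solid tori. ∎

## 5 From essential curves to cores

**Proposition 9.** *Let $W$ be a union of disjoint solid tori in the interior of $N$, with hyperbolic exterior. Suppose that its interior contains a bounded link $L$ with one component in each solid torus, each component being homotopically essential in $N$. Then the core of $W$ is isotopic to a bounded link.*

*Proof.* Pass to a bounded subdivision with $L$ in its 1–skeleton. The manifold $N\setminus L$ is irreducible, and $\partial W$ is incompressible in it. Isotope $\partial W$ in $N\setminus L$ to a normal surface with as few points on edges as possible.

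We use the following observation twice. Let $X$ be an embedded vertical annulus in the parallelity bundle on either side of $\partial W$. Suppose that $X$ misses the edges and crosses some face, and that $\partial X$ bounds an annulus $X'\subset\partial W$. *Then replacing $X'$ by $X$ does not give a surface isotopic to $\partial W$ in $N\setminus L$.*

Indeed, if $X'$ meets an edge, the new surface has fewer points on edges. If not, take a rectangle between two parallel normal arcs that $X$ crosses, and the fibre of $X$ nearest to one end of it. This fibre and the two subarcs leading from it to that end form a returning arc of the new surface. In both cases an isotopy would contradict minimality.

**Claim 1.** Every loop in the horizontal boundary of the parallelity bundle outside $W$ is null-homotopic in $\partial W$.

*Proof of the claim.* Otherwise the base of the bundle contains a two-sided simple closed curve that is essential in the exterior of $W$. The vertical annulus over this curve is incompressible. It is boundary parallel, since the exterior is hyperbolic. This contradicts the observation.

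Call a parallelity handle inside $W$ **deep** if both of its neighbours across $\partial W$ are parallelity handles too. The handles of higher index that meet a deep handle are deep. So the deep handles form an $I$–bundle $\mathcal B$. By Claim 1, all loops in its horizontal boundary are null-homotopic in $\partial W$.

Each tetrahedron contains at most 16 of the 0–handles of $W$ that are not deep. At most six of them are not parallelity handles, and there are at most two more for each of the at most five normal disc types present.

**Claim 2.** The two boundary curves of each vertical boundary annulus $X$ of $\mathcal B$ bound disjoint discs in $\partial W$.

*Proof of the claim.* They bound discs $E_1$ and $E_2$. Suppose that $E_1\subset E_2$. Then $X$ does not lie in a single tetrahedron, so it crosses a face. By irreducibility of $N\setminus L$, replacing $E_2$ by $X\cup E_1$ gives an isotopic surface. This contradicts the observation.

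Thus $X$ cuts off a ball $B_X\subset W$ that meets $\partial W$ in two discs. Any two of these balls are nested or disjoint.

Every component of $\mathcal B$ lies in one of them. Its base is orientable, since $W$ contains no projective plane. One of its two horizontal boundary components therefore lies in a disc of $\partial W$ bounded by one of its own boundary curves. The component lies in the ball cut off by the corresponding annulus.

Regard each maximal ball $B_X$ as a single 2–handle. This gives a handle structure on $W$ in which no 0– or 1–handle is deep, and which satisfies the incidence bounds of Theorem 1. Up to isotopy, the 0– and 1–handles have only finitely many possible configurations in each tetrahedron and across each face. Put them in fixed polyhedral positions, and give them affine structures from a fixed finite list. Theorem 1 now provides a core in each solid torus, and together these form a bounded link. ∎

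**Theorem 10.** *There is a constant $C$ with the following property. Let $N$ be a compact orientable 3–manifold whose interior is hyperbolic of finite volume, let $\Gamma\subset N$ be a well collared geodesic link, and let $\mathcal T$ be any triangulation of $N$. Then $\Gamma$ is isotopic to a link that misses the edges of $\mathcal T$ and meets each tetrahedron in at most $C$ straight segments.*

*Proof.* Take the open solid tori of Proposition 6 for $t=1$, and the link $L$ of Proposition 8. Let $W$ consist of compact concentric solid tori containing $L$ in their interior. The core of $W$ is isotopic to $\Gamma$, and the complement of a geodesic link is hyperbolic [12]. Apply Proposition 9. ∎

The cover $N'$, the subdivision $\mathcal T'$ and the planes may all be arbitrarily complicated. They do not affect $C$, which depends only on the count of seven special pieces per face and on Section 5.

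## 6 Applications

### 6.1 Dehn fillings

**Corollary 11.** *There is a constant $C'$ such that, for every orientable cusped hyperbolic 3–manifold $M$ of finite volume and every filling $\alpha$ of all its cusps that avoids finitely many slopes on each cusp,*
$$c(M(\alpha))\ \le\ c(M,\alpha)\ \le\ C'\,c(M(\alpha)).$$

*Proof.* The first inequality holds by definition. By Thurston's Dehn filling theorem [19], after excluding finitely many slopes on each cusp, the cores are geodesics of $M(\alpha)$ shorter than $\ell_0$.

Let $\mathcal T$ be a minimal triangulation of $M(\alpha)$, with $n$ tetrahedra. By Theorem 10, the cores are simplicial in a bounded subdivision of $\mathcal T$. Subdivide twice more and remove their regular neighbourhood. This triangulates $M$ with $O(n)$ tetrahedra, and each filling slope $\alpha_j$ is an embedded edge loop.

After one further subdivision, choose a second embedded edge loop on each torus that crosses $\alpha_j$ at a single vertex. The procedure in [9, §4] removes all other boundary vertices, at a bounded cost each, while keeping both loops in the 1–skeleton. Each boundary torus now has two triangles, and $\alpha_j$ is an edge. Layer a tetrahedron on $\alpha_j$ and fold along the new edge. This gives $M(\alpha)$ with $O(n)$ tetrahedra, and all implied constants are universal. ∎

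### 6.2 Link diagrams

**Corollary 12.** *There is a constant $C''$ such that, if $K\subset S^3$ is a hyperbolic link and $\Gamma$ is a well collared geodesic link in its complement, then $\operatorname{cr}(K\cup\Gamma)\le C''\operatorname{cr}(K)$.*

*Proof.* Extend a minimal diagram of $K$ to a triangulation of $S^2$ with $O(\operatorname{cr}(K))$ triangles. View $S^3$ as the suspension of $S^2$. Subdivide the suspension of each triangle into boundedly many tetrahedra, so that $K$ is a subcomplex missing the poles. After two barycentric subdivisions, the exterior of $K$ is a subcomplex too.

By Theorem 10, we may take $\Gamma$ to be bounded in this triangulation of the exterior. Then boundedly many straight segments of $K\cup\Gamma$ lie over each triangle of $S^2$. The projection of $\Gamma$ misses the vertices of $S^2$, since the lines over them lie in the 1–skeleton. So the projection of each segment of $\Gamma$ meets boundedly many others. A small perturbation gives a diagram of $K\cup\Gamma$ with $O(\operatorname{cr}(K))$ crossings. ∎
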